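\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\df}{def}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[H\"older continuity along $\LL$-geodesics]{H\"older continuity along $\LL$-geodesics in Ricci flows and applications to distance distortion and non-branching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a two-sided distance distortion estimate which holds on every closed Ricci flow, with no assumption on curvature or collapsing. The distances between two minimizing $\LL$-geodesics with the same base point, taken at any two interior times, are comparable. The constant depends only on the dimension, the reduced lengths, and how far the two times are from the ends. We also show that the pointed Nash entropy and the heat kernel geometry at small scales are H\"older continuous along such geodesics. It follows that $\LL$-geodesics do not branch in limits of Ricci flows. In a noncollapsed limit, the interior of an $\LL$-geodesic is either entirely regular or entirely singular.
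\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we establish counterparts for the Ricci flow of the H\"older continuity theorem of Colding--Naber \cite{CN12} and the non-branching theorem of Deng \cite{D25}. The second takes the form of a Lipschitz estimate, which we state first.

Throughout, $(M^n,g_t)_{t\in[-2,0]}$ is a Ricci flow on a closed connected manifold, with scalar curvature $R$ and distance functions $d_t$. Other time intervals are covered by parabolic rescaling. Fix $p\in M$. A \emph{curve based at $p$} is a piecewise smooth $\gamma:[-1,0]\to M$ with $\gamma(0)=p$. Following Perelman \cite{P02}, put
\[
\LL(\gamma)=\int_{-1}^0\sqrt{-t}\,\big(|\dot\gamma|^2_{g_t}+R(\gamma(t),t)\big)\,dt .
\]
Let $L(x,t)$ be the infimum of the same integral over curves on $[t,0]$ from $x$ to $p$. The \emph{defect} of $\gamma$ is $\df(\gamma)=\LL(\gamma)-L(\gamma(-1),-1)$. Curves of zero defect are the minimizing $\LL$-geodesics.

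\begin{thm}[Distance distortion along $\LL$-geodesics]\label{main1}
For $\delta\in(0,\frac12)$ and $A\geq1$ there is $C=C(n,\delta,A)$ with the following property. If $\gamma_1,\gamma_2$ are minimizing $\LL$-geodesics based at $p$ with $\LL(\gamma_i)\le A$, then for all $t_1,t_2\in[-1+\delta,-\delta]$,
\[
C^{-1}d_{t_1}\big(\gamma_1(t_1),\gamma_2(t_1)\big)\le d_{t_2}\big(\gamma_1(t_2),\gamma_2(t_2)\big)\le C\,d_{t_1}\big(\gamma_1(t_1),\gamma_2(t_1)\big).
\]
\end{thm}

In other words, moving along these geodesics is a uniformly bi-Lipschitz map between the subsets of the two time slices that they pass through. The ends have to be excluded, since distinct minimizers can meet there.

The usual distortion estimates follow fixed points of $M$. They require a bound on the Ricci curvature, as in \cite{H95,P02}, or on the scalar curvature and the entropy, as in \cite{BZ17}. For general flows, Bamler \cite{B20} proved a substitute for the lower distortion bound. He lists an upper bound among the estimates missing from the theory, and explains that a neckpinch on $S^2\times S^1$ rules out the naive version \cite[Section 1.4]{B20}. Theorem \ref{main1} recovers both bounds by following $\LL$-geodesics instead.

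For the next theorem, write $d\nu_{x,t;t'}=K(x,t;\cdot,t')\,dg_{t'}$ for the conjugate heat kernel measure. With $K_x=K(x,t;\cdot,t-\rho)$, define
\[
\NN_{x,t}(\rho)=-\int K_x\log K_x\,dg_{t-\rho}-\frac n2\log(4\pi\rho)-\frac n2,
\qquad
O_\rho(x,y;t)=\int\frac{2K_xK_y}{K_x+K_y}\,dg_{t-\rho}.
\]
The first is the pointed Nash entropy \cite{HN14}, which plays the role of the logarithmic volume ratio of a ball of radius $\sqrt\rho$. We call the second the \emph{overlap}. The quantity $\sqrt{1-O_\rho}$ is Le Cam's distance between the two kernels, and on $\mathbb R^n$ it is an increasing function of $|x-y|/\sqrt\rho$.

\begin{thm}[H\"older continuity of entropy and heat kernel geometry]\label{main2}
There are $C,r_0>0$ depending only on $n,\delta,A$ with the following property. Let $0<r\le r_0$, let $\gamma$ be based at $p$ with $\LL(\gamma)\le A$ and $\df(\gamma)\le r^2$, and let $t_1,t_2\in[-1+\delta,-\delta]$.
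\begin{enumerate}
\item $\big|\NN_{\gamma(t_1),t_1}(r^2)-\NN_{\gamma(t_2),t_2}(r^2)\big|\le C\big(|t_1-t_2|^{1/2}+r\big)$.
\item Put $\mu_t=\nu_{\gamma(t),t;t-r^2}$. There is a diffeomorphism $\Psi$ of $M$ with $\Psi_*\mu_{t_1}=\mu_{t_2}$ such that, for every $0<\lambda\le r^2$,
\begin{multline*}
\iint\big|O_\lambda(\Psi x,\Psi y;t_2-r^2)-O_\lambda(x,y;t_1-r^2)\big|\,d\mu_{t_1}(x)\,d\mu_{t_1}(y)\\
\le \frac{Cr}{\sqrt\lambda}\,|t_1-t_2|^{1/2}.
\end{multline*}
\end{enumerate}
\end{thm}

Statement (2) compares geometries through their heat kernels. We do not prove H\"older continuity of Riemannian balls in the Gromov--Hausdorff distance, which is the form of the static theorems in \cite{CN12,D25}.

To pass to limits we use the spacetime distance $d^*$ of Fang--Li \cite{FL25}; see also \cite[Section 2.1]{LW26}. We only need its value on pairs of points in one time slice, which is
\[
d^*\big((x,t),(y,t)\big)=\inf_{\lambda\ge0}\max\big\{\sqrt\lambda,\ W^{t-\lambda}(\nu_{x,t;t-\lambda},\nu_{y,t;t-\lambda})\big\}.
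\]
Here $W^t$ is the $1$-Wasserstein distance of $g_t$, and $t-\lambda$ stays a fixed amount away from the initial time. A \emph{Ricci flow limit space} $Z$ is a pointed Gromov--Hausdorff limit of the spacetimes of flows $(M^n_i,g_{i,t})$, with the distances $d^*$ and base points $(p_i,0)$. It is \emph{noncollapsed} if the pointed Nash entropies of these flows are uniformly bounded below.

By an \emph{$\LL$-geodesic in $Z$} we mean a pointwise limit of spacetime curves $t\mapsto(\gamma_i(t),t)$, where $\gamma_i$ is based at $p_i$, $\sup_i\LL(\gamma_i)<\infty$ and $\df(\gamma_i)\to0$. We do not ask that the $\gamma_i$ be minimizers. In the static case, this is the distinction between arbitrary geodesics and limit geodesics which separates \cite{D25} from \cite{CN12}.

\begin{thm}[Non-branching]\label{main3}
In any Ricci flow limit space, two $\LL$-geodesics which meet at some time in $(-1,0)$ agree on all of $(-1,0)$.
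\end{thm}

Let $\epsilon_n$ be the constant in Bamler's $\epsilon$-regularity theorem, recalled as Theorem \ref{epsreg}. Define the \emph{entropy radius}
\[
\mathfrak r(x,t)=\max\{r\le\tfrac12:\NN_{x,t}(r^2)\ge-\epsilon_n\},
\]
so that $|\Rm|\le(\epsilon_n\mathfrak r)^{-2}$ everywhere.

\begin{thm}[Propagation of regularity]\label{main4}
There is $c=c(n,\delta,A)>0$ with the following property. If $\gamma$ is based at $p$, $\LL(\gamma)\le A$, $t_1,t_2\in[-1+\delta,-\delta]$ and $\df(\gamma)\le c^2\mathfrak r(\gamma(t_1),t_1)^2$, then
\[
\mathfrak r(\gamma(t_2),t_2)\ge c\,\mathfrak r(\gamma(t_1),t_1).
\]
In a noncollapsed Ricci flow limit space, an $\LL$-geodesic which passes through a regular point at some time in $(-1,0)$ lies in the regular set at all such times.
\end{thm}

The closest earlier results concern the convexity of the regular set in static or self-similar spaces. This was proved for noncollapsed Einstein limits in \cite{CN12}, for singular Calabi--Yau spaces by Chen--Wang \cite{CW14}, for limits of shrinkers by Huang--Li--Wang \cite{HLW21}, and for the negative time slices of tangent flows by Li--Wang \cite{LW26}. Each of these settings has a lower bound on the Ricci or Bakry--\'Emery curvature. No such bound is available here.

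\subsection{Outline of paper and proof}
We take from \cite{CN12} the idea of smoothing a distance function by the heat flow, and then bounding its Hessian in $L^2$ along a geodesic. In \cite{CN12,D25} that bound is converted into geometric information by volume doubling, the segment inequality and an induction. The time slices of a general Ricci flow satisfy neither inequality with uniform constants, so we argue differently.

After the preliminaries of Section \ref{s2}, the proof has three steps.
\begin{itemize}
\item In Subsection \ref{s31} we smooth $-L$ by the heat flow. A multiple of the resulting Hessian differs from $\Ric$ by a tensor which is bounded in $L^2$ against the conjugate heat kernels based along the curve. Neither term need be bounded by itself. The computation is a localized, Hamilton--Jacobi form of the monotonicity of transport costs found by Topping \cite{T09} and Lott \cite{L09}; compare \cite{BGL15} in the static case.
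\item In Subsection \ref{s32} we deduce that these kernels solve a continuity equation, up to an error which is small in a weighted $H^{-1}$ norm. Such norms of derivatives of heat kernels appear in the work of Gigli--Mantegazza \cite{GM14}. The vector field in our equation is the same for all curves, so it cancels when we differentiate an overlap. This gives Theorem \ref{main2}, and shows that two kernels which are close at one time stay close.
\item Closeness of two kernels does not in general bound the distance between their base points. In Section \ref{s4} we show that a minimizing $\LL$-geodesic passes near the center of every kernel based at one of its later points. The usual proof of such a statement compares upper and lower heat kernel bounds, and loses a term depending on the entropy. The continuity equation avoids this loss, and Theorem \ref{main1} follows.
\end{itemize}
Theorems \ref{main3} and \ref{main4} are proved in Section \ref{s5}.

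\section{Preliminaries}\label{s2}

\subsection{Heat flow}
We refer to \cite[Section 2]{B20} for background. The maximum principle gives $R\ge-n$ for $t\ge-\frac32$. Let $\Box=\partial_t-\Delta$. If $\Box\psi=\Box\psi'=0$, then
\begin{equation}\label{evol}
\Box\ip{\nabla\psi}{\nabla\psi'}=-2\ip{\nabla^2\psi}{\nabla^2\psi'},\qquad
\Box R=2|\Ric|^2,\qquad [\partial_t,\Delta]=2\ip{\Ric}{\nabla^2\,\cdot\,}.
\end{equation}
Every smooth function $F$ satisfies Duhamel's formula
\begin{equation}\label{duh}
F(x,t)=\int F\,d\nu_{x,t;t_0}+\int_{t_0}^t\!\int\Box F\,d\nu_{x,t;t'}\,dt'.
\end{equation}
The heat flow does not increase Lipschitz constants. Hence the distance $W^t$ between two conjugate heat kernel measures at time $t$ is nondecreasing in $t$.

We will also use the bound $\int(|\nabla\log K|^2+R)\,d\nu_{x,t;t-\rho}\le n/2\rho$ for $K=K(x,t;\cdot,t-\rho)$. It comes from Perelman's monotonicity formula; see \cite[Section 5]{B20}. For $t\geq -1$ and $\rho\le\frac12$ it gives
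\begin{equation}\label{fisher}
\int|\nabla\log K|^2\,d\nu_{x,t;t-\rho}\le\frac n\rho .
\end{equation}

\begin{lem}[Overlap and Wasserstein distance]\label{OW}
Fix $x,y,t$ and put $D(\lambda)=W^{t-\lambda}(\nu_{x,t;t-\lambda},\nu_{y,t;t-\lambda})$.
\begin{enumerate}
\item If $D(\lambda)\le8\sqrt\lambda$, then $O_{33\lambda}(x,y;t)\ge\frac12$.
\item If $O_\rho(x,y;t)\ge\frac14$, then $D(\rho)\le8\sqrt\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
Note that $\min(k,k')\le 2kk'/(k+k')\le2\min(k,k')$ for $k,k'>0$.

For (1), let $\psi$ solve the heat equation from time $t_0=t-33\lambda$, with $|\psi|\le1$. The function $\psi^2+2(t'-t_0)|\nabla\psi|^2$ is a subsolution in the time variable $t'$. So $|\nabla\psi|\le1/(8\sqrt\lambda)$ at time $t-\lambda$, and therefore $|\psi(x,t)-\psi(y,t)|\le1$. The two kernels at time $t_0$ thus satisfy $\int|K_x-K_y|\le1$, which means $\int\min(K_x,K_y)\ge\frac12$.

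For (2), let $f$ be smooth and $1$-Lipschitz at time $t-\rho$, and let $\psi$ be its heat flow. By \eqref{duh} applied to $\psi^2$, the variance of $f$ under either kernel is at most $2\rho$. The measure $\min(K_x,K_y)\,dg_{t-\rho}$ has mass at least $\frac18$. The triangle inequality in $L^2$ of this measure gives $|\psi(x,t)-\psi(y,t)|/\sqrt8\le2\sqrt{2\rho}$.
\end{proof}

\subsection{Entropy and regularity}
The function $\NN_{x,t}(\rho)$ is continuous and nonincreasing in $\rho$, and tends to $0$ as $\rho\to0$. Write $P^-(x,t;r)=B_{g_t}(x,r)\times[t-r^2,t]$.

\begin{thm}[{$\epsilon$-regularity and its converse \cite[Section 10]{B20}}]\label{epsreg}
Suppose that the flow is defined on $[t-r^2,t]$.
\begin{enumerate}
\item There is $\epsilon_n\in(0,1)$ such that $\NN_{x,t}(r^2)\ge-\epsilon_n$ implies $|\Rm|\le(\epsilon_nr)^{-2}$ on $P^-(x,t;\epsilon_nr)$.
\item For every $\epsilon>0$ there is $\vartheta=\vartheta(n,\epsilon)>0$ such that, if $|\Rm|\le r^{-2}$ on $P^-(x,t;r)$ and $\NN_{x,t}(r^2)\ge-\epsilon^{-1}$, then $\NN_{x,t}(\vartheta^2r^2)\ge-\epsilon$.
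\end{enumerate}
\end{thm}

This theorem is used only for Theorem \ref{main4}.

\subsection{Subsolutions of the Hamilton--Jacobi equation}
Let $I=[a,b]\subset[-1,0)$ and put $w(t)=2\sqrt{-t}$. From now on, a \emph{subsolution} is a smooth function $u$ on $M\times I$ with
\[
\beta:=\frac w2R-\partial_tu-\frac{|\nabla u|^2}{2w}\ge0 .
\]
For a piecewise smooth curve $\alpha:I\to M$ define
\begin{align}
E(\alpha)&=1+\int_I\big(|\dot\alpha|^2+|R|\big)\,dt,\notag\\
\df_u(\alpha)&=\int_I\frac w2\big(|\dot\alpha|^2+R\big)\,dt-u(\alpha(b),b)+u(\alpha(a),a)\notag\\
&=\int_I\Big(\beta+\frac w2\Big|\dot\alpha-\frac{\nabla u}w\Big|^2\Big)dt .\label{defid}
\end{align}
Since $R\ge-n$, a curve $\gamma$ based at $p$ with $\LL(\gamma)\le A$ satisfies
\begin{equation}\label{energy}
\int_{-1}^0\sqrt{-t}\,\big(|\dot\gamma|^2+|R|\big)\,dt\le A+2n .
\end{equation}

\begin{lem}\label{smooth}
For every $\epsilon>0$ there is a subsolution $u$ such that $\df_u(\gamma|_I)\le\df(\gamma)+\epsilon$ for all curves $\gamma$ based at $p$.
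\end{lem}

\begin{proof}
The function $L$ is locally Lipschitz for $t<0$; see \cite{P02,KL08}. By concatenation, the increase of $u_0=-L$ along any curve is at most $\int\frac w2(|\dot\alpha|^2+R)\,dt$. This has two consequences. First, $u_0$ satisfies $\beta\ge0$ wherever it is differentiable. Second, $\df_{u_0}(\gamma|_I)\le\df(\gamma)$, because the defects of the remaining pieces of $\gamma$ are nonnegative.

Now mollify $u_0$ in finitely many charts and use a partition of unity. The inequality $\beta\ge0$ is convex in the derivatives of $u$. We therefore obtain smooth functions which are uniformly close to $u_0$ and satisfy $\beta\ge-\epsilon'$, with $\epsilon'$ as small as we wish. Subtracting $\epsilon't$ finishes the proof.
\end{proof}

\section{Estimates on the heat flow approximations of subsolutions}\label{s3}

In this section we fix $\kappa>0$, an interval $I=[a,b]\subset[-1,-\kappa]$ of length greater than $2\kappa$, and a subsolution $u$ on $M\times I$. Put $J=[a+\kappa,b-\kappa]$. The constants $C,c,\rho_0$ depend only on $n$ and $\kappa$, and $0<\rho\le\rho_0$. For a curve $\alpha:I\to M$ we write
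\[
Q(\alpha)=\df_u(\alpha)+\rho E(\alpha),\qquad \mu_s=\nu_{\alpha(s),s;s-\rho}\quad(s\in J).
\]

\subsection{The Hessian estimate}\label{s31}
We will run the heat flow for a time $h(s)$ which equals $\rho$ on $J$ and vanishes at the ends of $I$. Choose a smooth $\eta:I\to[0,1]$ with $\eta=1$ on $J$, $\eta(a)=\eta(b)=0$ and $|\eta'|\le2/\kappa$, and put $h=\rho\eta^2$. If $\rho_0$ is small, then
\begin{equation}\label{hbounds}
|h'|\le C\sqrt{\rho h}\le C\rho\le\tfrac12 .
\end{equation}
For $(s,z)\in I\times[0,1]$ define
\[
t(s,z)=s-(1-z)h(s)\in I,\qquad \theta=\partial_st=1-(1-z)h'\in[\tfrac12,\tfrac32].
\]
For functions of $(x,s,z)$, the metric and $w$ are always evaluated at time $t(s,z)$. Let $\PP=\partial_z-h\Delta$. For fixed $s$ this is the operator $h\Box$. Define $H$ by
\[
\PP H=0,\qquad H(\cdot,s,0)=u(\cdot,t(s,0)),
\]
and put
\[
X=\frac{\nabla H}w,\qquad S=\frac{\nabla^2H}w-\Ric .
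\]
The function $H$ is smooth, including where $h=0$. Indeed, the heat flow of $u(\cdot,t')$ from time $t'$ to time $t$ is smooth in $(x,t,t')$ on $\{t\ge t'\}$. Note that $H$, $X$ and $S$ do not depend on a curve.

Given $\alpha$, write $\nu_{s,z}=\nu_{\alpha(s),s;t(s,z)}$. Formula \eqref{duh} becomes
\begin{equation}\label{duh2}
F(\alpha(s),s,1)=\int F\,d\nu_{s,z}+\int_z^1\!\int\PP F\,d\nu_{s,z'}\,dz' .
\end{equation}
We introduce four functions of $s$:
\begin{align*}
v&=|\dot\alpha(s)-X(\alpha(s),s,1)|^2, & G&=h\int_0^1\!\int|S|^2\,d\nu_{s,z}\,dz,\\
m&=1+|\dot\alpha(s)|^2+|R|(\alpha(s),s), & Y&=\sup_z\int|X|^2\,d\nu_{s,z}.
\end{align*}

\begin{prop}[Hessian estimate]\label{hess}
Every curve $\alpha$ satisfies
\[
\int_J\Big(v+G+\int\beta\,d\mu_s\Big)ds\le CQ(\alpha),\qquad \int_JY\,ds\le\frac{CQ(\alpha)}\rho .
\]
\end{prop}

\begin{proof}
Apply \eqref{duh2} to $R$ and use $R\ge-n$. This gives, for every $z$,
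\begin{equation}\label{Rbound}
\int|R|\,d\nu_{s,z}+h\int_0^1\!\int|\Ric|^2\,d\nu_{s,z'}\,dz'\le Cm .
\end{equation}
Next apply \eqref{duh2} to $|\nabla H|^2$, using $\PP|\nabla H|^2=-2h|\nabla^2H|^2$ and $\nabla^2H=w(S+\Ric)$. Together with \eqref{Rbound}, this gives
\begin{equation}\label{Ybound}
Y\le C(v+G+m).
\end{equation}

Consider
\[
B=\partial_sH+\frac\theta{2w}|\nabla H|^2-\frac{\theta w}2R .
\]
At $z=0$ we have $B=-\theta\beta$. Differentiating $\PP H=0$ in $s$ yields
\[
\PP\,\partial_sH=h'\Delta H+2h\theta\ip{\Ric}{\nabla^2H}.
\]
By \eqref{evol}, the quadratic terms in $\PP B$ form a square:
\[
\PP B=-h\theta w|S|^2+h'w(\tr S+R)+\partial_z\Big(\frac\theta{2w}\Big)|\nabla H|^2-\partial_z\Big(\frac{\theta w}2\Big)R .
\]
Both $\partial_z\theta=h'$ and $\partial_zw=hw'$ are bounded by $C\rho$. By \eqref{hbounds}, $|h'w\tr S|\le\frac12h\theta w|S|^2+C\rho$. Hence
\[
\PP B\le-ch|S|^2+C\rho\big(1+|X|^2+|R|\big).
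\]
Combining this with \eqref{duh2}, \eqref{Rbound} and \eqref{Ybound}, we find
\begin{equation}\label{Bbound}
-B(\alpha(s),s,1)\ge\frac12\int\beta\,d\nu_{s,0}+cG-C\rho(v+G+m).
\end{equation}

At $z=1$ we have $\theta=1$ and $t=s$, so
\[
\frac d{ds}H(\alpha(s),s,1)=B(\alpha(s),s,1)+\frac w2\big(|\dot\alpha|^2+R\big)-\frac w2v .
\]
Since $h(a)=h(b)=0$, the function $H(\cdot,s,1)$ equals $u(\cdot,s)$ for $s=a$ and $s=b$. Integration therefore gives
\[
\df_u(\alpha)=\int_I\Big(\frac w2v-B(\alpha(s),s,1)\Big)ds .
\]
Insert \eqref{Bbound}, and choose $\rho_0$ so small that the term $C\rho(v+G)$ is absorbed. Since $\int_Im\,ds\le E(\alpha)$, and $\nu_{s,0}=\mu_s$ on $J$, the first estimate follows. The second follows from the first and \eqref{Ybound}.
\end{proof}

\subsection{An approximate continuity equation}\label{s32}
In integrals against $\mu_s$, all quantities are taken at $z=0$, that is, at time $s-\rho$. In particular $X=\nabla u/w$ there.

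\begin{prop}[Transport of conjugate heat kernels]\label{transport}
For every curve $\alpha$ there is a function $e\ge0$ on $J$, with $\int_Je^2\,ds\le CQ(\alpha)$, such that for all $f\in C^\infty(M)$,
\[
\Big|\frac d{ds}\int f\,d\mu_s-\int\ip X{\nabla f}\,d\mu_s\Big|\le e(s)\,\|\nabla f\|_{L^2(\mu_s)}
\]
at every $s\in J$ where $\alpha$ is smooth.
\end{prop}

\begin{proof}
On $J$ we have $h=\rho$ and $\theta=1$. Solve $\PP\psi=0$ with $\psi(\cdot,s,0)=f$, so that $\int f\,d\mu_s=\psi(\alpha(s),s,1)$. Put $F=\partial_s\psi+\ip X{\nabla\psi}$. Then $F=\ip X{\nabla f}$ at $z=0$, and \eqref{evol} gives
\[
\PP F=-2\rho\ip S{\nabla^2\psi}-\rho\frac{w'}w\ip X{\nabla\psi}.
\]
By the chain rule and \eqref{duh2},
\begin{equation}\label{err}
\frac d{ds}\int f\,d\mu_s-\int\ip X{\nabla f}\,d\mu_s
=\ip{\dot\alpha-X}{\nabla\psi}(\alpha(s),s,1)+\int_0^1\!\int\PP F\,d\nu_{s,z}\,dz .
\end{equation}
Bochner's formula in \eqref{evol} shows that, for each $z\in[0,1]$,
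\[
\int|\nabla\psi|^2\,d\nu_{s,z}+2\rho\int_0^z\!\int|\nabla^2\psi|^2\,d\nu_{s,z'}\,dz'=\|\nabla f\|^2_{L^2(\mu_s)} .
\]
At $z=1$ the first term is $|\nabla\psi|^2(\alpha(s),s,1)$. The Cauchy--Schwarz inequality in \eqref{err} now proves the claim with
\[
e=\sqrt v+\sqrt{2G}+C\rho\sqrt Y .
\]
The bound on $\int_Je^2\,ds$ is Proposition \ref{hess}.
\end{proof}

We apply this proposition to three test functions.

\begin{cor}\label{three}
Let $\alpha,\alpha'$ be curves on $I$ and let $s_1,s_2\in J$.
\begin{enumerate}
\item The overlap $O(s)=O_\rho(\alpha(s),\alpha'(s);s)$ satisfies
\[
|O(s_1)-O(s_2)|\le C\Big(\frac{Q(\alpha)+Q(\alpha')}\rho\Big)^{1/2}|s_1-s_2|^{1/2}.
\]
\item The entropy $\NN(s)=\NN_{\alpha(s),s}(\rho)$ satisfies
\[
|\NN(s_1)-\NN(s_2)|\le C\Big(\frac{Q(\alpha)}\rho\Big)^{1/2}|s_1-s_2|^{1/2}+C\big(E(\alpha)Q(\alpha)\big)^{1/2}.
\]
\item If $s,s+\rho\in J$, then
\[
W^{s-\rho}\big(\nu_{\alpha(s),s;s-\rho},\ \nu_{\alpha(s+\rho),s+\rho;s-\rho}\big)\le CQ(\alpha)^{1/2}.
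\]
\end{enumerate}
\end{cor}

\begin{proof}
Let $K,K'$ be the densities of the measures $\mu_s,\mu'_s$ attached to $\alpha,\alpha'$. Let $e,e'$ be the corresponding functions from Proposition \ref{transport}.

(1) We have
\[
O(s)=\min_\varphi\Big(\int2\varphi^2\,d\mu_s+\int2(1-\varphi)^2\,d\mu_s'\Big),
\]
with the smooth minimizer $\varphi=K'/(K+K')$. The derivative of $O$ can therefore be computed with $\varphi$ frozen. Put $f=2\varphi^2$ and $f'=2(1-\varphi)^2$. Then
\[
K\nabla f+K'\nabla f'=4\big(\varphi K-(1-\varphi)K'\big)\nabla\varphi=0 .
\]
So when we apply Proposition \ref{transport} to $(\alpha,f)$ and to $(\alpha',f')$, the two terms containing $X$ cancel.

Since $\nabla\varphi=\varphi(1-\varphi)\nabla\log(K'/K)$ and $\varphi K\le K'$, we have
\[
K|\nabla f|^2\le32\big(K|\nabla\log K|^2+K'|\nabla\log K'|^2\big).
\]
The same bound holds for $K'|\nabla f'|^2$. By \eqref{fisher}, $|dO/ds|\le C(e+e')/\sqrt\rho$. Integrate and use the Cauchy--Schwarz inequality.

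(2) Differentiating $\int K\,dg_{s-\rho}=1$ gives $\int\partial_sK\,dg_{s-\rho}=\int R\,d\mu_s$. Also $-\int\ip X{\nabla\log K}\,d\mu_s=\int\diver X\,d\mu_s$, and $\diver X-R=\tr S$. Proposition \ref{transport} with $f=\log K$, together with \eqref{fisher}, thus yields
\[
\Big|\frac{d\NN}{ds}-\int\tr S\,d\mu_s\Big|\le\frac{Ce}{\sqrt\rho}.
\]
To estimate the remaining integral, put $T=w\tr S=\Delta H-wR$. By \eqref{evol},
\[
\PP T=\rho\big(2w\ip{\Ric}S-w'R\big).
\]
By \eqref{duh2} and \eqref{Rbound}, the oscillation in $z$ of $\int T\,d\nu_{s,z}$ is at most $C(\sqrt{mG}+\rho m)$. Its average over $z\in[0,1]$ has absolute value at most $C\sqrt{G/\rho}$. Hence
\[
\Big|\frac{d\NN}{ds}\Big|\le C\Big(\frac{e+\sqrt G}{\sqrt\rho}+\sqrt{mG}+\rho m\Big).
\]
Integrate, using Proposition \ref{hess} and $\rho E(\alpha)\le(E(\alpha)Q(\alpha))^{1/2}$.

(3) Let $\psi$ be the heat flow of a smooth $1$-Lipschitz function at time $s-\rho$. For $s'\in[s,s+\rho]$ we have $\psi(\alpha(s'),s')=\int\psi(\cdot,s'-\rho)\,d\mu_{s'}$. As $|\nabla\psi|\le1$, Proposition \ref{transport} gives
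\[
\Big|\frac d{ds'}\psi(\alpha(s'),s')\Big|\le\Big|\int\Delta\psi\,d\mu_{s'}\Big|+\sqrt{Y(s')}+e(s') .
\]
Integration by parts and \eqref{fisher} bound the first term by $\sqrt{n/\rho}$. The integral of the right side over $[s,s+\rho]$ is then at most $CQ(\alpha)^{1/2}$, because $Q(\alpha)\ge\rho$. Kantorovich duality finishes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{s4}

From now on $\kappa=\delta/8$, $I=[-1,-\kappa]$ and $J=[-1+\kappa,-2\kappa]$. Unless indicated otherwise, constants depend on $n,\delta,A$.

Given $r>0$, we take the subsolution $u$ of Lemma \ref{smooth} with $\epsilon=r^2$. By \eqref{energy}, every curve $\gamma$ based at $p$ with $\LL(\gamma)\le A$ and $\df(\gamma)\le r^2$ then satisfies
\begin{equation}\label{Qbound}
E(\gamma|_I)\le C,\qquad Q(\gamma|_I)\le C\rho\quad\text{whenever }r^2\le\rho\le\rho_0 .
\end{equation}

\subsection{H\"older continuity}

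\begin{proof}[Proof of Theorem \ref{main2}]
Take $\rho=r^2$ and $\alpha=\gamma|_I$. Statement (1) follows from Corollary \ref{three}(2) and \eqref{Qbound}.

For (2), note that $\mu_s$ has a smooth positive density. We can therefore solve a weighted Poisson equation on $M$ for a function $\zeta_s$ such that
\[
\int\ip{\nabla\zeta_s}{\nabla f}\,d\mu_s=\frac d{ds}\int f\,d\mu_s-\int\ip X{\nabla f}\,d\mu_s\qquad\text{for all }f\in C^\infty(M).
\]
The equation is solvable because the right side vanishes on constants. The field $\nabla\zeta_s$ is smooth in space and piecewise smooth in $s$. Taking $f=\zeta_s$ shows that $\|\nabla\zeta_s\|_{L^2(\mu_s)}\le e(s)$.

Let $(\Psi_s)_{s\in J}$ be the flow of $X+\nabla\zeta_s$ with $\Psi_{t_1}=\mathrm{id}$. The measures $\mu_s$ solve the continuity equation for this field, so $(\Psi_s)_*\mu_{t_1}=\mu_s$. Put $\Psi=\Psi_{t_2}$.

Consider the curves $\alpha_x(t)=\Psi_{t+\rho}(x)$ on the interval $I'=J-\rho\subset I$. Along them $\dot\alpha_x-\nabla u/w=\nabla\zeta_{t+\rho}$. By \eqref{defid}, \eqref{Rbound} and Propositions \ref{hess} and \ref{transport},
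\begin{align*}
\int\df_u(\alpha_x)\,d\mu_{t_1}(x)&\le\int_J\Big(\int\beta\,d\mu_s+e^2\Big)ds\le Cr^2,\\
\int E(\alpha_x)\,d\mu_{t_1}(x)&\le1+C\int_J(Y+e^2+m)\,ds\le C .
\end{align*}
Now apply Corollary \ref{three}(1) to the pair $\alpha_x,\alpha_y$, with $I'$ in place of $I$ and $\lambda$ in place of $\rho$. This is allowed, since $t_1-\rho$ and $t_2-\rho$ lie at distance at least $\kappa$ from the ends of $I'$. Integrating in $x,y$ and using Jensen's inequality bounds the left side of (2) by
\[
C\Big(\frac{r^2+\lambda}\lambda\Big)^{1/2}|t_1-t_2|^{1/2}.\qedhere
\]
\end{proof}

\subsection{Distance distortion}
The following version of Theorem \ref{main1} allows a positive defect.

\begin{prop}[Close kernels stay close]\label{stable}
There are $C_1,r_1>0$ with the following property. Let $0<r\le r_1$, and let $\gamma_1,\gamma_2$ be based at $p$ with $\LL(\gamma_i)\le A$ and $\df(\gamma_i)\le r^2$. Put
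\[
D(s,\lambda)=W^{s-\lambda}\big(\nu_{\gamma_1(s),s;s-\lambda},\ \nu_{\gamma_2(s),s;s-\lambda}\big).
\]
If $D(s,r^2)\le r$ for one $s\in J$, then $D(s',C_1^2r^2)\le C_1r$ for all $s'\in J$.
\end{prop}

\begin{proof}
By Corollary \ref{three}(1) and \eqref{Qbound}, there is an integer $k=k(n,\delta,A)$ with the following property. For every $\rho\in[r^2,\rho_0]$, the overlap $O_\rho(\gamma_1(s),\gamma_2(s);s)$ varies by at most $\frac14$ on each subinterval of $J$ of length at most $1/k$.

Suppose that $r^2\le\lambda\le\rho_0/33$, $s,s'\in J$ and $|s-s'|\le1/k$. The two parts of Lemma \ref{OW} then give
\[
D(s,\lambda)\le8\sqrt\lambda\quad\Longrightarrow\quad D(s',33\lambda)\le8\sqrt{33\lambda}.
\]
Any two times in $J$ are joined by $k$ such steps. Take $C_1=8\cdot33^{k/2}$ and $r_1=\sqrt{\rho_0}/C_1$. We obtain $D(s',33^kr^2)\le C_1r$ for all $s'\in J$. The claim follows because $D$ is nonincreasing in $\lambda$.
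\end{proof}

\begin{prop}[$\LL$-geodesics follow the centers of their kernels]\label{center}
Let $\gamma$ be a minimizing $\LL$-geodesic based at $p$ with $\LL(\gamma)\le A$. For $t<t'$ in $J$,
\begin{equation}\label{c1}
W^t\big(\delta_{\gamma(t)},\nu_{\gamma(t'),t';t}\big)\le C(n,\delta)\,E(\gamma|_I)^{1/2}\,(t'-t)^{1/2}.
\end{equation}
Moreover, for $t\in[-1+\delta,-\delta]$,
\begin{equation}\label{c2}
W^t\big(\delta_{\gamma(t)},\nu_{p,0;t}\big)\le C(n,\delta,A).
\end{equation}
\end{prop}

\begin{proof}
Write $E=E(\gamma|_I)$. Since $\df(\gamma)=0$, Lemma \ref{smooth} provides, for each $\rho\le\rho_0$, a subsolution with $Q(\gamma|_I)\le2\rho E$.

Suppose first that $t'-t\le\rho_0$, and put $\lambda_j=2^{-j}(t'-t)$. For $j\ge1$, Corollary \ref{three}(3) with $\rho=\lambda_j$ and $s=t+\lambda_j$ gives
\[
W^t\big(\nu_{\gamma(t+\lambda_j),t+\lambda_j;t},\ \nu_{\gamma(t+\lambda_{j-1}),t+\lambda_{j-1};t}\big)\le C(n,\delta)\sqrt{E\lambda_j}.
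\]
The flow is smooth, so these measures converge to $\delta_{\gamma(t)}$ as $j\to\infty$. Summing over $j$ proves \eqref{c1} in this case. In general, cut $[t,t']$ into at most $1+1/\rho_0$ intervals of length at most $\rho_0$. Then use the triangle inequality and the monotonicity of $W^t$.

For \eqref{c2}, put $s_j=2^{-j}t$ and
\[
a_j=W^{s_j}\big(\delta_{\gamma(s_j)},\nu_{\gamma(s_{j+1}),s_{j+1};s_j}\big).
\]
By \eqref{c1}, $a_0\le C$. For $j\ge1$, rescale parabolically so that $[2s_j,0]$ becomes $[-1,0]$. The rescaled flow is defined on $[-2,0]$, and the rescaled restriction of $\gamma$ is minimizing. By \eqref{energy}, it has $E\le C|s_j|^{-1/2}$. Apply \eqref{c1} at the times $-\frac12$ and $-\frac14$ and scale back. This gives $a_j\le C|s_j|^{1/4}$.

Finally, $\nu_{\gamma(s_j),s_j;t}\to\nu_{p,0;t}$. By monotonicity, the left side of \eqref{c2} is at most $\sum_ja_j\le C$.
\end{proof}

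\begin{proof}[Proof of Theorem \ref{main1}]
By symmetry it is enough to prove the upper bound. Let $r>d_{t_1}(\gamma_1(t_1),\gamma_2(t_1))$. We show that $d_{t_2}(\gamma_1(t_2),\gamma_2(t_2))\le Cr$. By \eqref{c2} this distance is always at most $C$. So we may assume that $r\le r_1$ and that $\lambda=C_1^2r^2$ is at most $\delta/2$.

By monotonicity, $D(t_1,r^2)\le r$. Apply Proposition \ref{stable} with $s'=t_2+\lambda\in J$ to get
\[
W^{t_2}\big(\nu_{\gamma_1(s'),s';t_2},\ \nu_{\gamma_2(s'),s';t_2}\big)\le\sqrt\lambda .
\]
By \eqref{c1}, these two measures lie within $C\sqrt\lambda$ of $\delta_{\gamma_1(t_2)}$ and $\delta_{\gamma_2(t_2)}$ respectively. The triangle inequality gives $d_{t_2}(\gamma_1(t_2),\gamma_2(t_2))\le C\sqrt\lambda=CC_1r$.
\end{proof}

\section{Applications}\label{s5}

\subsection{Non-branching}

\begin{proof}[Proof of Theorem \ref{main3}]
Let the two geodesics be the limits of $\gamma_{1,i}$ and $\gamma_{2,i}$, and suppose that they meet at $t_1\in(-1,0)$. Given $t_2\in(-1,0)$, choose $\delta$ with $t_1,t_2\in[-1+\delta,-\delta]$. Choose also a common bound $A$ for the $\LL$-lengths.

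Fix $0<r\le r_1$. For large $i$ both defects are at most $r^2$, and the $d^*$-distance between the two curves at time $t_1$ is less than $r$. By monotonicity, the latter implies $D(t_1,r^2)\le r$. Proposition \ref{stable} then shows that the $d^*$-distance at time $t_2$ is at most $C_1r$. Let $i\to\infty$ and then $r\to0$.
\end{proof}

\subsection{The regular set}

\begin{proof}[Proof of Theorem \ref{main4}]
Apply the two parts of Theorem \ref{epsreg} in succession, and use the monotonicity of $\NN$. We find $\vartheta_n>0$ such that, for all $\vartheta\le\vartheta_n$,
\[
\NN_{x,t}(r^2)\ge-\epsilon_n\quad\Longrightarrow\quad\NN_{x,t}(\vartheta^2r^2)\ge-\epsilon_n/2 .
\]
Let $C,r_0$ be the constants of Theorem \ref{main2}. Choose $\vartheta\le\min(\vartheta_n,r_0,1)$ and an integer $k$ with $C(k^{-1/2}+\vartheta)\le\epsilon_n/2$.

Let $t,t'\in[-1+\delta,-\delta]$ with $|t-t'|\le1/k$. Suppose that $r\le\frac12$ and $\df(\gamma)\le\vartheta^2r^2$. Theorem \ref{main2}(1), at scale $\vartheta r$, gives
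\[
\mathfrak r(\gamma(t),t)\ge r\quad\Longrightarrow\quad\mathfrak r(\gamma(t'),t')\ge\vartheta r .
\]
Using this $k$ times proves the first assertion with $c=\vartheta^k$.

In a noncollapsed limit, a point is regular exactly when the curvature radii of points converging to it stay bounded below \cite{FL25}. By Theorem \ref{epsreg}, this is equivalent to a lower bound on their entropy radii. Suppose that the limit of the curves $\gamma_i$ is regular at time $t_1\in(-1,0)$. Then $\liminf_i\mathfrak r(\gamma_i(t_1),t_1)>0$, while $\df(\gamma_i)\to0$. The first assertion therefore applies for large $i$. It gives $\liminf_i\mathfrak r(\gamma_i(t_2),t_2)>0$ for every $t_2\in(-1,0)$.
\end{proof}

\end{document}
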